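\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\area}{{\rm area}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}

\begin{document}
\title{A random covering criterion for quadratic Julia sets to have positive area}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We attach a sequence of integer intervals to every irrational number $\alpha$, and prove that the Julia set of $e^{2\pi i\alpha}z+z^2$ can have positive area only if a random half of these intervals almost surely covers all large integers. A stronger form of this condition, involving one absolute constant, is sufficient. When the large partial quotients of $\alpha$ are sparse, and in particular on the classes of Qiao and Qu, the covering condition is both necessary and sufficient. The proof combines Poincar\'e series with the sector renormalization of Dudko and Lyubich.
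\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
For an irrational number $\alpha=[a_1,a_2,\cdots]\in(0,1)$, let
$$P_\alpha(z)=e^{2\pi i\alpha}z+z^2 .$$
The origin is the center of a Siegel disk when $\alpha$ is a Brjuno number, and is a Cremer point otherwise \cite{Yoc95}. We study how $\alpha$ decides whether the Julia set $J(P_\alpha)$ has positive area. The area is zero for bounded type \cite{McM98}, and more generally when $\log a_n=O(\sqrt n)$ \cite{PZ}. Buff and Ch\'eritat \cite{BC} constructed Siegel and Cremer parameters for which it is positive.

Explicit conditions for positive area were found by Qiao and Qu \cite{QQ}, and their work is the closest to ours. Following them, let $\mathcal C$ be the set of non-Brjuno numbers, and let $\mathcal E$ be the set of Brjuno numbers for which the critical point is not on the boundary of the Siegel disk. Their condition $Q(\mathfrak M,\mathfrak l,\mathfrak p)$ asks that any two large indices with partial quotients greater than $\mathfrak M$ differ by less than $\mathfrak l$ or by at least $\mathfrak p$. They proved that $\area(J(P_\alpha))>0$ if $\alpha\in\mathcal C\cup\mathcal E$ satisfies $Q(\mathfrak M,\mathfrak l,\mathfrak p)$ and $\mathfrak p$ is large in terms of $\mathfrak M$ and $\mathfrak l$. They also recall the following problem (see \cite{Ch09}).

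\begin{question}\label{Q}
For exactly which irrational numbers $\alpha$ is $\area(J(P_\alpha))>0$?
\end{question}

We answer it on a class containing the classes of \cite{QQ}. For arbitrary $\alpha$ we give a necessary condition and a sufficient condition which differ only in the value of one constant.

\subsection{Statement of main results.}
Define $\theta_n\in(-\frac12,\frac12)$ by $\theta_0\equiv\alpha$ and $\theta_{n+1}\equiv-1/\theta_n$ modulo $1$. Put $\ell_n=\log(1/|\theta_n|)$ and consider Yoccoz's maps \cite{Yoc02}
$$h_n(y)=\begin{cases}e^y,&y\le\ell_n,\\ e^{\ell_n}(y-\ell_n+1),&y\ge\ell_n.\end{cases}$$
Let $Y_{n,n}=0$ and $Y_{n,m+1}=h_m(Y_{n,m})$. The \emph{shadow} of level $m$ is
$$I_m:=\{0\le n\le m:\ Y_{n,m}<\ell_m\}.$$
Since $Y_{n,m}$ decreases with $n$, it is an interval of integers ending at $m$. We set
$$\kappa(n,m):=\#\{j:\ n\le j<m,\ n\in I_j\},\qquad \kappa(n):=\kappa(n,\infty).$$

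Keep each shadow with probability $\frac12$, independently of the others. We call $\alpha$ a \emph{covering number} if almost surely the kept shadows cover all large integers.

\begin{theorem}[Necessary condition]\label{T1}
For every irrational $\alpha$, if $J(P_\alpha)$ has positive area, then $\alpha$ is a covering number.
\end{theorem}

For $C\ge0$, we say that $\alpha$ satisfies $A(C)$ if there is a summable sequence $\nu_m\ge0$ such that
$$\sum_{m\ge n}\nu_m\,2^{-\kappa(n,m)}\ \ge\ C\nu_n+2^{-\kappa(n)}+2^{-n}\quad\text{for all large }n.$$
Every covering number satisfies $A(0)$; see \eqref{last}. Thus $A(0)$ is necessary for positive area.

\begin{theorem}[Sufficient condition]\label{T2}
There is an absolute constant $\mathbf C\ge1$ such that $J(P_\alpha)$ has positive area for every irrational $\alpha$ satisfying $A(\mathbf C)$.
\end{theorem}

Let $\log^*x$ be the number of times the logarithm must be applied to $x$ to reach a value $\le1$. The upper Banach density of $E\subseteq\mathbb N$ is $\lim_{L\to\infty}\sup_n\#(E\cap[n,n+L))/L$.

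\begin{theorem}[Characterization]\label{T3}
There is an absolute constant $\delta>0$ with the following property. Let $\mathfrak M\ge1$ and $E=\{n:a_n>\mathfrak M\}$.
\begin{itemize}
\item[(a)] If $E$ has upper Banach density less than $\delta\,2^{-\log^*\mathfrak M}$, then
$$\area(J(P_\alpha))>0\iff\alpha\text{ is a covering number}.$$
\item[(b)] Every $\alpha\in\mathcal C\cup\mathcal E$ is a covering number. For such $\alpha$ the area is positive as soon as the ordinary upper density of $E$ is less than $\delta\,2^{-\log^*\mathfrak M}$.
\end{itemize}
\end{theorem}

Under $Q(\mathfrak M,\mathfrak l,\mathfrak p)$ the upper Banach density of $E$ is at most $\mathfrak l/\mathfrak p$. So Theorem \ref{T3} contains both main theorems of \cite{QQ}, for all $\mathfrak p>\mathfrak l\,2^{\log^*\mathfrak M}/\delta$. It also decides the area for every other rotation number satisfying $Q(\mathfrak M,\mathfrak l,\mathfrak p)$. Here is an example.

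\begin{corollary}\label{C1}
Let $\mathfrak p>1/\delta$. Suppose that $a_n=1$ for $\mathfrak p\nmid n$ and $a_{j\mathfrak p}=A_j$, where $2\le A_j\le A_{j+1}\le2^{A_j}$. Then
$$\area(J(P_\alpha))>0\iff\sum_j2^{-\log^*A_j}<\infty.$$
\end{corollary}

\subsection{Strategy of the proof.}
As in the work of Avila and Lyubich on Feigenbaum maps \cite{AL08,AL22}, we view an orbit as a random walk on the renormalization levels and use the Poincar\'e series of exponent $2$. This series counts the visits of Lebesgue measure to a set. It gives a number $\pi_n$ which measures the traffic through level $n$.

In the first step we compare the mass which enters the deep part of level $m$ with the mass which leaves it. Up to $O(\pi_m)$, the entering mass is the mass absorbed by the Siegel disk plus the area of the Julia set (Lemma \ref{balance}).

In the second step we compute the entering mass. Level $n$ contributes about $\pi_n$, and this contribution is halved at each later level whose shadow contains $n$ (Lemma \ref{survive}). The factor $\frac12$ is the one in the density estimate of Buff and Ch\'eritat \cite{BC} for perturbed Siegel disks. We need it with summable errors.

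The two steps give linear inequalities for $(\pi_n)$. They are matched with the covering condition by a last exit decomposition, a classical tool for random coverings \cite{Dv,FFS}.

\subsection{The remaining case.}
We expect that $\area(J(P_\alpha))>0$ for every covering number. This would settle Question \ref{Q}, and also the conjecture of \cite{QQ} that the area is positive on all of $\mathcal C\cup\mathcal E$. We do not prove it. The numbers left undecided are the covering numbers which fail $A(\mathbf C)$. They include numbers whose partial quotients grow so fast that $\kappa(n,m)=m-n$ for all $n\le m$.

\section{Sector renormalization and pseudo-Siegel disks}

\subsection{Notations}
\begin{itemize}
\item $a\preceq b$ means $a\le Cb$, and $a\asymp b$ means $a\preceq b\preceq a$. Unless stated otherwise, these constants and those in $O(\cdot)$ do not depend on $\alpha$, on the level, or on the time $t$ below. The word ``definite'' has the same meaning.
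\item $f=P_\alpha$ and $J=J(P_\alpha)$. The critical point is $c_0$ and $v=f(c_0)$. We put $\iota(z)=2c_0-z$, so that $f\circ\iota=f$. The Siegel disk is $\Delta$, which is empty in the Cremer case.
\item $\D_r=\{|x|<r\}$. The \emph{height} of $x=e^{iw}\in\D$ is $y=\im w=\log(1/|x|)$.
\item $\B_k$ is the band $\{k\le y<k+1\}$. For $E\subseteq\B_k$, $|E|$ is the proportion of $\B_k$ occupied by $E$ in the coordinate $w$.
\end{itemize}

\subsection{The sector bounds.}
The Mother Hedgehog $H$ is a full continuum containing $0$ and $c_0$, and $f:H\to H$ is a homeomorphism \cite{DL}. Hence $f^{-1}(H)=H\cup\iota H$ and $H\cap\iota H=\{c_0\}$. By Lim \cite{Lim}, the interior of $H$ is $\Delta$, and $\partial H$ is the postcritical set and has zero area.

The next theorem collects the results on renormalization which we take from the literature. Properties (S1)--(S5) are the sector bounds of Dudko and Lyubich \cite{DL2}. Accounts of them are in \cite[\S1.2]{DL}, \cite[\S2]{Lim} and \cite[\S4]{DLL}; for the multiplicity of parabolic limits see also \cite[Proposition 7.8]{DLZ}. Property (S6) is contained in the Key Distortion Lemma of \cite{Lim}.

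\begin{theorem}[Dudko and Lyubich; Lim]\label{sector}
For every irrational $\alpha$ and $n\ge1$ there are a Jordan sector $S^n$, with vertex $0$ and with $v$ in its interior, and a map $\Psi_n:S^n\to\D$ with the following properties. All constants are absolute.
\begin{itemize}
\item[(S1)] $\Psi_n$ is conformal inside $S^n$. It glues the two sides, which are identified by an iterate $f^{q'}$, to a slit $\Gamma_n$. It projects the first return map to $S^n$ to a holomorphic map $f_n:U_n\to\D$ with $f_n(x)=e^{2\pi i\theta_n}x+O(x^2)$. The return time $r(x)$ equals $q$ on one of the two sectors bounded by $\Gamma_n$ and its preimage at $0$, and $q+q'$ on the other. Here $q,q'$ are coprime, $q>q'$ and $q\ge2^n$.
\item[(S2)] $S^{n+1}\subseteq S^n$, and $S_n:=\Psi_n(S^{n+1})$ meets $\Gamma_n$ only at $0$. We have $\Psi_{n+1}=\psi_n\circ\Psi_n$, where $\psi_n$ glues the sides of $S_n$ by $f_n$ and projects the first return map of $f_n$ to $f_{n+1}$.
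\item[(S3)] $H_n:=\Psi_n(H\cap S^n)$ is a full continuum with $f_n(H_n)=H_n$. It lies in a uniform closed quasidisk $\hat Z_n\supseteq\D_\rho$, the pseudo-Siegel disk, whose $\rho$-neighborhood lies in $U_n$. The map $f_n$ is injective on $\hat Z_n$ and has one critical point $c_n$ there. This point is simple, lies in $H_n\cap\partial\hat Z_n$, and is mapped to $\Psi_n(v)$. The set $\Gamma_n\cap\hat Z_n$ is a uniform quasiarc in $H_n$.
\item[(S4)] These maps and sets form a precompact family as $\alpha$ and $n$ vary, and the limits still satisfy {\rm(S2)} and {\rm(S3)}, with a Lavaurs map as the return map in the parabolic case. In particular $\psi_n$ and $\psi_n^{-1}$ are equicontinuous at $0$. A limit of maps $f_n$ with multiplier $1$ has nonzero second derivative at $0$.
\item[(S5)] For $E\subseteq U_n$, let the \emph{tower} over $E$ be
$$\T_n(E):=\{f^j(\Psi_n^{-1}x):\ x\in E,\ 0\le j<r(x)\}.$$
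Then $\T_n(H_n)=H$, and the sets $\T_n(U_n)$ decrease to $H$.
\item[(S6)] If $x\in S_n$ has height $y\ge\ell_n+B_0$, then the height $y'$ of $\psi_n(x)$ satisfies $|\theta_n|\,y'=y-\ell_n+O(1)$.
\end{itemize}
\end{theorem}

The slits and their iterates are ignored when we compute areas. The next visit to $S^n$ of a point $f^j(\Psi_n^{-1}x)$ of $\T_n(\D_\rho)$ determines $f_n(x)$, hence $x$ and $j$. So there is a projection
$$p_n:\T_n(\D_\rho)\to\D_\rho,\qquad f^j(\Psi_n^{-1}x)\mapsto x,$$
and $f$ is injective on $\T_n(\D_\rho)$. Moreover,
\begin{equation}\label{miss}
\T_n(\D_\rho)\cap\iota H=\emptyset .
\end{equation}
Indeed, a common point would have $f_n(x)\in H_n$, so $x\in H_n$. It would then lie in $H\cap\iota H=\{c_0\}$, and $x$ would be critical.

Let $\Pi_n$ be the strip between two consecutive lifts of $\Gamma_n$ to the $w$-plane. We use the quasiarc property in the following form: for $y_2>y_1\ge\log(1/\rho)$,
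\begin{equation}\label{strip}
{\rm diam}\big(\Pi_n\cap\{y_1\le\im w\le y_2\}\big)\preceq1+y_2-y_1 .
\end{equation}

\begin{lemma}\label{charts}
Let $n\ge2$.
\begin{itemize}
\item[(a)] If $x$ is at definite distance from $0$ and $\partial\D$, then each branch of $\Psi_n^{-1}$ at $x$ extends to a univalent map $\xi$ on a disk of definite radius, on which $\xi^{-1}(H)=H_n$.
\item[(b)] Let $w_0\in\Pi_n$ have large height $k$. Then $w\mapsto\Psi_n^{-1}(e^{iw})$ extends from $\Pi_n$ to a map $\xi$ on a disk about $w_0$ of radius $R\asymp\min\{k,2^n\}$. The maps $f^j\circ\xi$, $0\le j\le2q$, are univalent with values in $\T_n(\D_\rho)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Write $\Psi_n^{-1}=\Psi_{n-1}^{-1}\circ\psi_{n-1}^{-1}$. The second factor is continued across the slit by $f_{n-1}^{\pm1}$, which locally preserves $H_{n-1}$. By (S2) and (S4), on a disk of definite radius this continuation is univalent and avoids $\Gamma_{n-1}$. The first factor is univalent off $\Gamma_{n-1}$.

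(b) After a reflection if necessary, the gluing and the return map read
\begin{equation}\label{fe}
\xi(w+2\pi)=f^{q'}(\xi(w)),\qquad \xi(F(w))=f^q(\xi(w)),
\end{equation}
where $F$ is a lift of $f_n$. These equations continue $\xi$ to both sides of $\Pi_n$. For $w\in\Pi_n$ and $l\in\mathbb Z$, the point $\xi(w+2\pi l)$ is the point at time $lq'$ on the orbit of $\xi(w)$, negative times being taken inside the tower. By \eqref{strip}, only $|l|\preceq R$ occur on the disk. Since $f_n^{\pm1}$ changes a height $y$ by $O(e^{-y})$, all the orbits involved stay in $\T_n(\D_\rho)$.

Suppose that $\xi(w+2\pi l)=\xi(w'+2\pi l')$ with $w,w'\in\Pi_n$ and $l\ge l'$. Then $(l-l')q'$ is a sum of $d$ return times, so it is congruent to $dq$ modulo $q'$. Hence $q'\mid d$. If $d>0$, this gives $l-l'\ge q\ge2^n$, which is excluded by the choice of $R$. So $d=0$, $l=l'$ and $w=w'$. Thus $\xi$ is univalent. So is $f^j\circ\xi$, because $f$ is injective on the tower.
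\end{proof}

\subsection{The change of heights.}
In the same way, the $f_n$-orbits from $\psi_n^{-1}(\D_\rho)$ up to their return to $S_n$ form a tower, which projects to $\D_\rho$. Let $T_n$ be this projection, restricted to the part of the tower over $\{y'\ge Y\}$, where $Y$ is a large constant. We write $y$ and $y'$ for the heights of $x$ and $T_n(x)$. For high type, finer estimates of the following kind are due to Cheraghi \cite{Che19}.

\begin{lemma}\label{heights}
There are constants $B\le B'$ such that the following hold if $Y$ is large.
\begin{itemize}
\item[(a)] The domain of $T_n$ lies in $\D_\rho$, and $y'\le h_n(y+B')$ on it.
\item[(b)] If $y\ge Y$ and $y\ge\ell_n+B$, then $T_n(x)$ is defined and $y'\ge h_n(y-B)+1$.
\item[(c)] Let $Y\le y\le\ell_n+B+1$, and consider the circle of height $y$. The proportion on which $T_n$ is defined and $y'<e^{3y/4}$ is $O(e^{-y/8})$. The proportion on which $T_n$ is defined and $y'\ge e^{3y/4}$ is at least $\frac12-O(e^{-y/8})$. The latter equals $\frac12+O(e^{-y/8})$ if $2y\le\ell_n+2$.
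\end{itemize}
\end{lemma}
\begin{proof}
After a reflection, $\theta:=\theta_n>0$. Write $\ell=\ell_n$. One iterate of $f_n$ changes the height by $O(e^{-y})$, and at most $1/\theta+1$ iterates of $S_n$ surround the origin. So (S6) spreads around the origin: if $B$ is large, every $x$ with $y\ge\ell+B$ lies in the tower, and $\theta y'=y-\ell+O(1)$. Conversely, if $L$ is large in terms of $B$, then by connectedness $y'\ge L/\theta$ forces $y>\ell+B+1$. This proves (b), and it proves (a) when $y'\ge L/\theta$.

In the remaining cases $\theta$ is as small as we wish, because $Y$ is large. By (S4), $|f_n''(0)|\asymp1$. So in the coordinate $\zeta=1/x$ the map $f_n$ is
$$\zeta\mapsto e^{-2\pi i\theta}\zeta+2\pi\beta+O(1/|\zeta|),\qquad|\beta|\asymp1 .$$
By \eqref{strip} we can choose $\Pi_{n+1}$ so that $|\re w|\preceq\im w$ on its upper part. Continue $\chi(w)=\psi_n^{-1}(e^{iw})$ from this strip as in \eqref{fe}, with $f_n$ in place of $f$, $q'=1$ and $q=\lfloor1/\theta\rfloor$. On the region $|w|\preceq1/\theta$ this involves boundedly many returns, so $\chi$ is defined there above a fixed height. It satisfies $\chi(w+2\pi)=f_n(\chi(w))$, it is invariant under a map $w\mapsto w-2\pi/\theta+O(e^{-\im w})$, and it is univalent on disks of radius $\asymp\im w$.

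Put $\zeta=1/\chi$. By the Koebe theorem, $\zeta(w+2\pi)-\zeta(w)=2\pi\zeta'(w)(1+O(1/\im w))$. Therefore, as long as $1/\rho\le|\zeta|\preceq1/\theta$,
\begin{equation}\label{ode}
\zeta'=-i\theta\zeta+\beta+O\Big(\frac1{\im w}+\frac1{|\zeta|}\Big).
\end{equation}
The equation without error term has the solution
$$\zeta_0(w)=\zeta_*(1-e^{-i\theta w}),\qquad\zeta_*=\beta/(i\theta).$$
On $W=\{|\re w|\le3\pi/(2\theta),\ Y/2\le\im w\le2L/\theta\}$ we have $|\zeta_0(w)|\asymp|w|$ and $|e^{i\theta w}|\asymp1$. We claim that
\begin{equation}\label{model}
\zeta(w)=\zeta_0(w)+O(\log|w|),\qquad w\in W.
\end{equation}

Fix a large constant $K$. By (S4), $|\chi|$ is uniformly small high up in $\Pi_{n+1}$. Harnack's inequality for $\log|\zeta|>0$ then gives a constant $y_0$ such that $|\zeta(iu)|\ge K$ for $u\ge y_0$. Also $\zeta(iy_0)=O(1)$ by (S4). Integrating \eqref{ode} along the imaginary axis gives $\zeta(iu)-\zeta_0(iu)=O(u/K)+O(\log u)$, where the first constant does not depend on $K$. Hence $|\zeta(iu)|\asymp u$, and a second integration gives \eqref{model} on the axis.

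For general $w\in W$, leave the axis at the height $\min\{|w|,2L/\theta\}$, move horizontally, and then move down to $w$. As long as $|\zeta|\asymp|w|$, the error in \eqref{ode} has integral $O(\log|w|)$ on this path. Since $|w|\ge Y/2$ is large, the estimate $|\zeta|\asymp|w|$ persists. This proves \eqref{model}.

Every $x$ in the domain of $T_n$ with $y'\le L/\theta$ equals $\chi(w)$ for some $w\in W$ with $\im w=y'+O(1)$. By \eqref{model}, $y'\preceq|w|\asymp e^y\preceq1/\theta$. This gives (a) for a large $B'$.

For (c), put $d(x)=|1/x-\zeta_*|-|\zeta_*|$. It is $1$-Lipschitz in $1/x$, and $d(1/\zeta_0(w))\asymp\im w$ on $W$. By \eqref{model}, $d(x)\ge-O(y)$ on the domain of $T_n$. Conversely, suppose that $d(x)\ge Ce^{3y/4}$ with $C$ large. Then $1/x=\zeta_0(w_0)$ with $|\re w_0|\le\pi/\theta$ and $d(x)\asymp\im w_0\le L/\theta$. By Rouch\'e's theorem, $x=\chi(w)$ with $w=w_0+O(y)$. So $T_n(x)$ is defined and $y'\ge e^{3y/4}$.

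Finally, write $1/x=-e^{y+i\phi}\zeta_*/|\zeta_*|$. Then
$$|1/x-\zeta_*|^2-|\zeta_*|^2=2e^y|\zeta_*|(\cos\phi+a),\qquad a=\frac{e^y}{2|\zeta_*|}\asymp e^{y-\ell}.$$
So $d(x)$ is $\cos\phi+a$ multiplied by a positive factor $\asymp e^y$. The angles with $|\cos\phi+a|\preceq e^{-y/4}$ have proportion $O(e^{-y/8})$. The angles with $\cos\phi+a>0$ have proportion between $\frac12$ and $\frac12+O(a)$. This proves (c).
\end{proof}

By (S2) and Lemma \ref{heights}(a), for $E\subseteq\{y\ge Y\}$ we have
\begin{equation}\label{nest}
\T_{n+1}(E)=\T_n(T_n^{-1}E),\qquad p_{n+1}=T_n\circ p_n\ \text{ on this set}.
\end{equation}

\section{The Poincar\'e series near the Mother Hedgehog}

\subsection{The entering measure.}
For $0\le t\le\infty$ let
$$G(z)=G^t(z):=\sum_{0\le j\le t}\ \sum_{f^j(u)=z}|(f^j)'(u)|^{-2},\qquad\text{so that}\qquad\int_EG=\sum_{0\le j\le t}\area(f^{-j}E).$$
We write $g^*G=(G\circ g)|g'|^2$. Suppose that $g$ is univalent on a disk of radius $R$ and omits $H$. Then $g^*G=\sum|\varphi'|^2$, where $\varphi$ runs over the univalent branches of the maps $f^{-j}\circ g$. So the Koebe theorem gives
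\begin{equation}\label{harnack}
|\nabla\log g^*G|\preceq1/R\quad\text{on the concentric disk of radius }R/2.
\end{equation}
A small disk near infinity has pairwise disjoint and uniformly bounded preimages. Since $\mathbb C\setminus H$ is connected, $G^\infty$ is locally bounded on it.

Define
$$\tau(E):=\int_{\iota E}G,\qquad\sigma_n(E):=\tau(\T_n(E))\quad(E\subseteq\D_\rho).$$
Thus $\tau(E)$ counts the orbits which merge with an orbit of $E$ from the other side of the critical point. By \eqref{miss}, $\sigma_n$ is finite on compact subsets of $\D_\rho$. By \eqref{nest},
\begin{equation}\label{push}
\sigma_{n+1}(E)=\sigma_n(T_n^{-1}E)\quad\text{for }E\subseteq\{y\ge Y\}.
\end{equation}

\begin{lemma}\label{equi}
There are constants $k_*,n_0$ such that, for $n\ge n_0$, $k,k'\ge k_*$ and $E\subseteq\B_k$,
\begin{itemize}
\item[(a)] $\sigma_n(E)\asymp|E|\,\sigma_n(\B_k)$ and $\sigma_n(\B_{k'})\preceq e^{|k-k'|/16}\sigma_n(\B_k)$;
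\item[(b)] if $k\le\ell_n+B$, then $\sigma_n(E)=\big(|E|+O(1/k+2^{-n})\big)\,\sigma_n(\B_k)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\xi$ be as in Lemma \ref{charts}(b), and put $\Sigma_r=\sum_{j<r}(\iota\circ f^j\circ\xi)^*G$. In the coordinate $w\in\Pi_n$, the density of $\sigma_n$ is $\Sigma_q$ on one sector and $\Sigma_{q+q'}$ on the other. By \eqref{miss} and \eqref{harnack}, both sums have logarithmic gradient $O(1/k+2^{-n})$. Since $q'<q$,
$$\Sigma_q(w)\le\Sigma_{q+q'}(w)\le\Sigma_q(w)+\Sigma_q(w+2\pi).$$
Together with \eqref{strip}, this gives (a).

If $k\le\ell_n+B$, a lift of $f_n$ is $O(e^{-k})$-close to the identity near the band, and one of the two sectors is a fundamental domain for it. The part of this sector in $\B_k$ has $\asymp e^k$ pairwise disjoint iterates of comparable area within bounded distance. So its proportion is $O(e^{-k})$. On the other sector the density is constant up to a factor $1+O(1/k+2^{-n})$. This gives (b).
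\end{proof}

We fix a large absolute integer $k_0\ge\max\{k_*,Y\}$; finitely many further lower bounds on it appear below. For $n\ge n_0$ put
$$\pi_n:=\sigma_n(\B_{k_0})>0,\qquad\R_n:=\T_n(\{y\ge k_0\}),\qquad M_n:=\tau(\R_n)<\infty .$$

\subsection{Bounded heights.}
For $x\in U_n$ and $0\le j<r(x)$, let $g_j=(\iota\circ f^j\circ\Psi_n^{-1})^*G$. On $\D_\rho$ the sum of these terms is the density of $\sigma_n$. We call $g_{r(x)-1}$ the \emph{last term}.

\begin{lemma}\label{low}
There is a constant $\varepsilon>0$, independent of $k_0$, such that the following hold for $n\ge n_0$ and for points $x$ of height at most $k_0$.
\begin{itemize}
\item[(a)] If $\dist(x,\hat Z_n)<\varepsilon$, then $\sum_{j\le r(x)-2}g_j(x)\preceq\pi_n$.
\item[(b)] If $x$ is at definite distance from $c_n$, and is close enough to $\hat Z_n$ in terms of that distance, then the last term is $\preceq\pi_n$.
\item[(c)] If $x$ is at definite distance from $H_n$ and $\partial\D$, then $(\Psi_n^{-1})^*G(x)\preceq\pi_n$.
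\end{itemize}
\end{lemma}
\begin{proof}
Between the heights $k_*$ and $k_0$, (a) and (b) follow from Lemma \ref{equi}(a). Consider a point of $\hat Z_n$ of height at most $k_*+1$. Near it we have $f^r\circ\xi=\tilde\xi\circ f_n$, where $r$ is the return time and $\xi,\tilde\xi$ are charts from Lemma \ref{charts}(a).

Suppose first that the point is at definite distance from $c_n$. By (S3) and (S4), on a disk of definite radius $f_n$ is univalent and maps only points of $H_n$ into $H_n$. So each $f^j\circ\xi$ with $j<r$ is univalent there, and it omits $\iota H$ by the argument for \eqref{miss}.

Next let $N$ be a disk-like neighborhood of $c_n$ of definite size on which $f_n$ is a double cover, with deck involution $x\mapsto x^*$. The map $\eta=f^{r-1}\circ\xi$ satisfies $(\eta-c_0)^2=\tilde\xi\circ f_n-v$. So $\eta$ is univalent on $N$, and $\eta(x^*)=\iota\eta(x)$. If $\eta(x)\in H$, then $x\in H_n$ or $x^*\in H_n$. In the second case $\eta(x)\in H\cap\iota H$, so $x=c_n$. Thus $\eta^{-1}(H)=H_n\cap N$. If $f^j\xi(x)\in\iota H$ for some $j\le r-2$, it follows that $x\in H_n$ and $f^j\xi(x)=c_0$. This contradicts the univalence of $\eta$.

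So \eqref{harnack} applies to every term near $\hat Z_n\setminus\{c_n\}$, and to every term but the last near $c_n$. The two sectors of (S1) cut $\hat Z_n$ into two Jordan disks, and removing the boundary point $c_n$ does not disconnect them. Inside each of them we join a given point to $\B_{k_*}$ by a chain of the disks above. By (S4), the chain can be taken of bounded length. This proves (a) and (b).

For (c), choose points $x_0,x_1$ near $c_n$ with $x_0\in{\rm int}(\hat Z_n)$ and $f_n(x_1)\notin f_n(\hat Z_n)$. Then $x_0^*$, $x_1$ and $x_1^*$ lie outside $\hat Z_n$. Since $\hat Z_n$ is a Jordan disk, they can be joined in $N\setminus\hat Z_n$. By (S4), the points and paths can be chosen uniformly. Now $\eta^*G(x_0^*)$ is comparable to the last term at $x_0$, so it is $\preceq\pi_n$ by (b). By \eqref{harnack}, $\eta^*G(x_1)+\eta^*G(x_1^*)\preceq\pi_n$. Since $G\ge1$, for bounded $u$ we have
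$$G(f(u))|f'(u)|^2\le|f'(u)|^2+G(u)+G(\iota u)\preceq G(u)+G(\iota u).$$
Taking $u=\eta(x_1)$ gives (c) at the point $f_n(x_1)$. The set $\D\setminus(H_n\cup\Gamma_n)$ is connected, and so are its analogues for the limits in (S4). So \eqref{harnack}, applied in the charts of Lemma \ref{charts}(a) along a chain of bounded length, gives (c) in general.
\end{proof}

\subsection{The balance of mass.}
Let $V_n$ be the $\varepsilon$-neighborhood of $H_n$. By (S3) and (S4) we can decrease $\varepsilon$ so that $f_n(V_n)$ stays at definite distance from $\partial\D$, and so that no point of $\D_\varepsilon$ has the same image as another point of $V_n$. We take $k_0$ so large that $\{y\ge k_0\}$ and its image under $f_n$ lie in $\D_\varepsilon$.

\begin{lemma}\label{balance}
\begin{itemize}
\item[(a)] There are numbers $\omega_t\ge0$, tending to $\area(J)$ as $t\to\infty$, such that for $t<\infty$ and $m\ge n_0$,
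$$M_m\le\tau(\Delta)+O(\pi_m)+\omega_t .$$
\item[(b)] For $t=\infty$ and $m\to\infty$, we have $\area(J)\le\tau(\R_m\setminus H)+O(\pi_m)+o(1)$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $Z=\T_m(V_m)\supseteq\R_m$. Let $D$ be a large disk about $c_0$ which contains $S^1$ and satisfies $f^{-1}(D)\Subset D$. Then $Z\cup\iota Z\subseteq D$.

(a) We first note that $Z\cap\iota\R_m=\emptyset$. Indeed, if $u\in Z$ and $\iota u\in\R_m$, these two points make their next visit to $S^m$ at the same place and time. By the choice of $\varepsilon$ they coincide. So $u=c_0$, contrary to \eqref{miss}.

Call $j\le t$ an \emph{entrance} of $z$ if $f^j(z)\in\iota\R_m$. Then $M_m$ is the integral of the number of entrances. One step after an entrance the orbit is in $Z$. It stays in $Z$ until it visits $X=\Psi_m^{-1}(f_m(V_m)\setminus V_m)$. So there is a visit to $X$ between any two entrances. The last entrance is also followed by a visit to $X$ by time $t$, unless $f^t(z)\in D$. Points of $\Delta$ have no entrances. Hence
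$$M_m\le\int_XG+\area(f^{-t}D\setminus\Delta).$$
The integral is $O(\pi_m)$ by Lemma \ref{low}(c). The sets $f^{-j}(\iota\Delta)$ are disjoint, and together with $\Delta$ they fill the interior of the filled Julia set. So $\omega_t:=\area(f^{-t}D\setminus\Delta)-\tau(\Delta)$ is nonnegative and tends to $\area(J)$.

(b) Almost every orbit in $J$ avoids $H$, because $\partial H$ has zero area. It accumulates only on $H$ \cite[Theorem 3.9]{McM94} and does not converge to $0$ \cite{PM}. By (S5) it accumulates at a point of $H\cap S^m\setminus\{0\}$, and the chart at that point shows that it enters $Z$. Also $\area(J\cap Z)=o(1)$ by (S5).

So it suffices to bound the area of the points whose orbit contains a point $z\notin Z$ with $f(z)\in Z\setminus H$. Write $f(z)=f^j(\Psi_m^{-1}x)$ with $x\in V_m$ and $0\le j<r(x)$.

If $j\ge1$, then $\iota z=f^{j-1}(\Psi_m^{-1}x)$. Either $\iota z\in\R_m\setminus H$, or $x$ has height less than $k_0$. In the second case $z$ lies in a set on which $\int G\preceq\pi_m$, by Lemma \ref{low}(a).

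Let $j=0$, and fix a small constant $\varepsilon'$. The points $x$ with $\dist(x,H_m)\ge\varepsilon'$ contribute $O(\pi_m)$ by Lemma \ref{low}(c). Otherwise $x=f_m(\tilde x)$ with $\tilde x$ as close to $H_m$ as we wish, and $\iota z=f^{r(\tilde x)-1}(\Psi_m^{-1}\tilde x)$. If $\tilde x$ were very close to $c_m$, both preimages $\eta(\tilde x)$ and $\eta(\tilde x^*)$ of $f(z)$ would lie in $Z$. So $\tilde x$ is at definite distance from $c_m$. Again, either $\iota z\in\R_m\setminus H$, or Lemma \ref{low}(b) puts $z$ in a set on which $\int G\preceq\pi_m$.
\end{proof}

\section{Passing the fjords}
In this section $t\le\infty$ is fixed, and we express $M_m$ and $\tau(\Delta)$ in terms of the $\pi_n$. We use that $h_n$ is convex and increasing, that $h_n(0)=1$, that $h_n'\ge2$ on $[1,\infty)$, and that $\max\{y+1,2y\}\le h_n(y)\le e^y$ for $y\ge0$.

\subsection{The chain of heights.}
For $k\ge k_0$ let $\mu_n(k)=\sigma_n(\B_k)$. Define
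$$Q_n(k,k')=\frac{\sigma_n(\B_k\cap T_n^{-1}\B_{k'})}{\mu_n(k)}\quad(k'>k_0),\qquad Q_n(k,k_0)=0 .$$
These are the transition probabilities of a Markov chain which dies with the remaining probability. Put
$$b_{n_0}=\mu_{n_0},\qquad b_{n+1}=\mu_{n+1}-\mu_nQ_n .$$
By \eqref{push}, $b_n\ge0$. We regard $b_n$ as the mass born at level $n$, so that $\mu_m$ is the distribution of all the mass alive at level $m$.

Let $n>n_0$. By Lemma \ref{heights}(a), $b_n$ vanishes above $k_1:=\lceil e^{k_0+B'}\rceil$. So Lemma \ref{equi}(a) gives
\begin{equation}\label{birth}
\pi_n=b_n(k_0)\le\sum_kb_n(k)\preceq\pi_n .
\end{equation}

A step from $k$ to $k'$ at level $n$ is \emph{regular} if $k\ge\ell_n+B$ or $k'\ge e^{2k/3}$. Put $A=4B'+5$.

\begin{lemma}\label{step}
\begin{itemize}
\item[(a)] Every step satisfies $2k'+A\le h_n(2k+A)$.
\item[(b)] Every regular step satisfies $\frac{k'-A}2\ge h_n(\frac{k-A}2)$ and $k'\ge\frac32k$.
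\item[(c)] If $k\ge\ell_n+B$, the chain does not die at this step.
\item[(d)] If $k<\ell_n+B$, an irregular step has probability $O(e^{-k/8})$. A regular step has probability at least $\frac12-O(1/k+2^{-n})$. If $2k\le\ell_n$, it has probability at most $\frac12+O(1/k+2^{-n})$.
\item[(e)] $\pi_{n+1}\preceq\pi_n$.
\end{itemize}
The constants in {\rm(d)} do not depend on $k_0$.
\end{lemma}
\begin{proof}
By convexity $h_n(2y)\ge2h_n(y)-1$. Lemma \ref{heights}(a) gives $k'\le h_n(k+B'+1)$. Hence
$$h_n(2k+A)\ge h_n(2k+2B'+2)+2(A-2B'-2)\ge2k'+A,$$
which is (a).

If $k\ge\ell_n+B$, then Lemma \ref{heights}(b) gives $k'\ge h_n(k-B)\ge2(k-B)$ and
$$k'\ge h_n(k-A)+2(A-B)\ge2h_n\big(\tfrac{k-A}2\big)+A .$$
If $k'\ge e^{2k/3}$, then $k'\ge2e^{k/2}+A$ because $k_0$ is large. This proves (b) and (c). Part (d) is Lemma \ref{heights}(c) combined with Lemma \ref{equi}.

For (e), write $\pi_{n+1}=\sigma_n(T_n^{-1}\B_{k_0})$. The set $T_n^{-1}\B_{k_0}$ lies above the height $\log k_0-B'\ge k_*$. Its part below the height $k_0$ has measure $\preceq\pi_n$. Its part in $\B_k$, $k\ge k_0$, has proportion $O(e^{-k/8})$ by Lemma \ref{heights}, hence measure $\preceq e^{-k/16}\pi_n$ by Lemma \ref{equi}(a).
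\end{proof}

\subsection{The surviving mass.}
For $n_0\le n\le m\le\infty$, let $F(n,m)$ be the mass born at level $n$ and still alive at level $m$. It decreases to $F(n,\infty)$ as $m\to\infty$, and
\begin{equation}\label{total}
M_m=\sum_{n=n_0}^mF(n,m).
\end{equation}
Fix an integer $s\ge2k_1+A$. Then $Y_{N,n}\ge2k_1+A$ whenever $n\ge N+s$.

\begin{lemma}\label{survive}
For $n_0+s\le n\le m\le\infty$,
$$\pi_n2^{-\kappa(n,m)}\preceq F(n,m)\preceq\pi_n2^{-\kappa(n-s,m)} .$$
\end{lemma}
\begin{proof}
We may assume $m<\infty$. For $y\ge0$ put $y_j=y$ and $y_{i+1}=h_i(y_i)$, and let
$$u_j(y)=2^{-\#\{i:\ j\le i<m,\ y_i<\ell_i\}} .$$
This function is nondecreasing in $y$, and $u_m=1$. Moreover, $u_{j+1}(h_j(y))$ equals $2u_j(y)$ if $y<\ell_j$, and equals $u_j(y)$ otherwise. Put
$$u_j^+(k)=(1+k^{-1/2})\,u_j(2k+A),\qquad u_j^-(k)=(1-k^{-1/2})\,u_j\big(\tfrac{k-A}2\big).$$
We claim that
\begin{equation}\label{super}
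Q_ju_{j+1}^+\le(1+O(2^{-j}))\,u_j^+,\qquad Q_ju_{j+1}^-\ge(1-O(2^{-j}))\,u_j^- .
\end{equation}

If $k\ge\ell_j+B$, both inequalities hold for each possible step, by Lemma \ref{step}(a)--(c).

Let $k<\ell_j+B$. By Lemma \ref{step}(a) and (d), $Q_ju_{j+1}^+(k)$ is at most $u_{j+1}(h_j(2k+A))$ times the sum of $O(e^{-k/8})$ and the probability of not dying. This probability is at most $\frac12+O(1/k+2^{-j})$ when $2k+A<\ell_j$. Hence in all cases
$$Q_ju_{j+1}^+(k)\le\big(1+O(1/k+2^{-j})\big)\,u_j(2k+A).$$
On the other hand $\frac{k-A}2<\ell_j$. So the regular steps alone give
$$Q_ju_{j+1}^-(k)\ge\big(1-O(1/k+2^{-j})\big)\,u_j\big(\tfrac{k-A}2\big).$$
Since $k_0$ is large, the terms $O(1/k)$ are smaller than $k^{-1/2}$. This proves \eqref{super}.

We may take $n_0$ so large that the products of the factors in \eqref{super} lie in $[\frac12,2]$. Iterating \eqref{super}, the probability of surviving from the state $k$ at level $n$ to level $m$ is $\succeq u_n(0)=2^{-\kappa(n,m)}$. For $k\le k_1$ it is
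$$\preceq u_n(2k_1+A)\le u_n(Y_{n-s,n})\le2^s\,2^{-\kappa(n-s,m)} .$$
Now apply \eqref{birth}.
\end{proof}

For a point $z$, the sequence of bands containing $p_n(z)$ is not distributed as our chain. The next lemma only uses that the two have the same distribution at each single level.

\begin{lemma}\label{absorb}
We have $\sum_{n\ge n_0}F(n,\infty)=\tau(\Delta)$, and $\tau(\R_m\cap H)\to\tau(\Delta)$ as $m\to\infty$.
\end{lemma}
\begin{proof}
We compute in two ways the number
$$\mathfrak a:=\lim_{N\to\infty}\limsup_{m\to\infty}\ \mu_m\{k:k\ge Y_{N,m}\}.$$

First use the chain. By Lemma \ref{step}(a), a path born at a level $n\ge N+s$ satisfies $k_m<Y_{N,m}$ throughout its life. The mass born before $N+s$ is finite. So $\mathfrak a\le\sum_nF(n,\infty)$.

By Lemma \ref{step}(b) and (d), from any state the probability of ever making an irregular step is $\preceq\sum_i\exp(-(3/2)^ik_0/8)$, which is less than $\frac12$. So almost every immortal path makes only regular steps from some level $N$ on. By Lemma \ref{step}(b) it then satisfies $k_m\ge Y_{N,m}$ for all $m\ge N$. Hence $\mathfrak a=\sum_nF(n,\infty)$.

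Now use the points. For $z\in\R_n$, let $k_n(z)$ be the index of the band containing $p_n(z)$. Then $\mu_n$ is the distribution of $k_n$ under $\tau$. If $z\in\R_n\setminus\R_{n-1}$, then $k_n(z)\le k_1$. Parts (a) and (b) of Lemma \ref{step} were proved pointwise. So $k_m(z)\ge Y_{N,m}$ forces $z\in\R_n$ for all $N+s\le n\le m$. By (S5), $\mathfrak a\le\tau(H)=\tau(\Delta)$.

Conversely, let $z\in\Delta\setminus\{0\}$ have modulus $\varrho<1$ in the linearizing coordinate $\Delta\to\D$. The set $\Delta_n=\Psi_n(\Delta\cap S^n)\subseteq\D$ is a rotation disk of $f_n$. In linearizing coordinates, the gluing is the power map with exponent $1/|\theta_0\cdots\theta_{n-1}|\ge2^n$. So $z$ lies over a point $x_n\in\Delta_n$ whose linearizing coordinate has modulus at most $\varrho^{2^n}$.

The inner radius of $\Delta_n$ about $0$ is $\preceq|\theta_n|$: for small $\theta_n$, (S4) gives a second fixed point at distance $\asymp|\theta_n|$. By the Koebe theorem, the height of $x_n$ exceeds $\ell_n+B+k_0+1$ for all large $n$. Thus $z\in\R_n$ for all large $n$, and its steps are eventually regular. Hence $k_m(z)\ge Y_{N,m}$ for some $N$ and all $m\ge N$. This gives $\mathfrak a\ge\tau(\Delta)$, and also the second assertion.
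\end{proof}

Since $\tau(\Delta)$ is at most the area of the filled Julia set, Lemmas \ref{survive} and \ref{absorb} give
\begin{equation}\label{finite}
\sum_{n\ge n_0}\pi_n2^{-\kappa(n)}<\infty .
\end{equation}

\section{The proof of the main theorems}
Let $\mathcal U_n$ be the event that $n$ lies in no kept shadow. It has probability $2^{-\kappa(n)}$ and depends only on the shadows of level $\ge n$. If $n\le m\le j$ and $n\in I_j$, then $m\in I_j$. So for every event $\mathcal L\subseteq\mathcal U_m$ which depends only on the shadows of level $\ge m$,
\begin{equation}\label{indep}
\mathbb P(\mathcal U_n\cap\mathcal L)=2^{-\kappa(n,m)}\,\mathbb P(\mathcal L),\qquad n\le m.
\end{equation}
Suppose that $\alpha$ is a covering number, and let $\lambda_m$ be the probability that $m$ is the last uncovered integer. Then $\sum\lambda_m\le1$, and \eqref{indep} gives
\begin{equation}\label{last}
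2^{-\kappa(n)}=\sum_{m\ge n}\lambda_m2^{-\kappa(n,m)} .
\end{equation}
So $A(0)$ holds with $\nu_m=\lambda_m+2^{-m}$.

\begin{proof}[The proof of Theorem \ref{T1}]
Take $t=\infty$ and fix $N\ge n_0$. By Lemmas \ref{balance}(b) and \ref{absorb},
$$\area(J)\le M_m-\tau(\Delta)+O(\pi_m)+o(1).$$
In \eqref{total}, the terms with $n<N+s$ have sum at most $\tau(\Delta)+o(1)$. By Lemmas \ref{survive} and \ref{step}(e), each other term is $\preceq\pi_{n-s}2^{-\kappa(n-s,m)}$. Since $\area(J)>0$, there is $m_1\ge N$ such that
\begin{equation}\label{flux}
\sum_{n=N}^m\pi_n2^{-\kappa(n,m)}\succeq\area(J)\quad\text{for all }m\ge m_1 .
\end{equation}

Fix $m_2\ge m_1$, and let $\mathcal L_m$ be the event that $m$ is the last uncovered integer in $[m_1,m_2]$. By \eqref{indep} and \eqref{flux},
$$\sum_{n\ge N}\pi_n2^{-\kappa(n)}\ge\sum_{m=m_1}^{m_2}\sum_{n=N}^m\pi_n\,\mathbb P(\mathcal U_n\cap\mathcal L_m)\succeq\area(J)\ \mathbb P\Big(\bigcup_{m=m_1}^{m_2}\mathcal U_m\Big).$$
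Let $m_2\to\infty$ and then $N\to\infty$. By \eqref{finite} the left side tends to $0$. So the probability that infinitely many integers are uncovered is $0$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{T2}]
Take $t<\infty$ and $m\ge N\ge n_0+s$. By \eqref{total} and Lemmas \ref{balance}(a) and \ref{absorb},
$$\sum_{n=N}^mF(n,m)\le M_m-\sum_{n<N}F(n,\infty)\le\sum_{n\ge N}F(n,\infty)+O(\pi_m)+\omega_t .$$
Put $e_n=2^{-\kappa(n)}+2^{-n}$. By Lemma \ref{survive} there is an absolute constant $\mathbf C\ge1$ such that
\begin{equation}\label{main}
\sum_{n=N}^m\pi_n2^{-\kappa(n,m)}\le\mathbf C\Big(\pi_m+\sum_{n\ge N}\pi_ne_{n-s}+\omega_t\Big).
\end{equation}

Suppose that $\alpha$ satisfies $A(\mathbf C)$ and that $\area(J)=0$. Since $t$ is finite, $\pi_n\le(t+1)\,\area(D)$ for all $n$. Together with \eqref{finite}, this makes all the sums below finite. Let $N$ be large, multiply \eqref{main} by $\nu_m$, and sum over $m\ge N$. Condition $A(\mathbf C)$ cancels the term $\mathbf C\sum\nu_m\pi_m$ and leaves
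$$\sum_{n\ge N}\pi_ne_n\le\epsilon_N\Big(\sum_{n\ge N}\pi_ne_{n-s}+\omega_t\Big),\qquad\epsilon_N:=\mathbf C\sum_{m\ge N}\nu_m\to0 .$$
By Lemma \ref{step}(e),
$$\sum_{n\ge N}\pi_ne_{n-s}\preceq\sum_{n\ge N}\pi_ne_n+\pi_N\max_{N-s\le n<N}e_n .$$
So for all large $N$, uniformly in $t$,
$$\pi_Ne_N\preceq\epsilon_N\Big(\pi_N\max_{N-s\le n<N}e_n+\omega_t\Big).$$

Now let $t\to\infty$. The positive number $\pi_N$ increases with $t$, and $\omega_t\to0$. Hence $e_N\preceq\epsilon_N\max_{N-s\le n<N}e_n$ for all large $N$. Since $\epsilon_N\to0$, the sequence $e_N$ decays faster than every geometric sequence. This contradicts $e_N\ge2^{-N}$.
\end{proof}

We recall how the $\theta_n$ are related to the $a_n$. There are indices $j(n)$ with $j(n+1)-j(n)\in\{1,2\}$ such that
\begin{equation}\label{cf}
a_{j(n)}<e^{\ell_n}<a_{j(n)}+2,
\end{equation}
and only entries equal to $1$ are skipped. This follows from $1-[1,a,\cdots]=[a+1,\cdots]$.

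\begin{proof}[The proof of Theorem \ref{T3}]
Let $\delta=1/(32\mathbf C)$, $\gamma=2^{-\log^*\mathfrak M-2}$ and $\epsilon=\gamma/(2\mathbf C)$. Let $w(m)$ be the number of levels $j<m$ with $e^{\ell_j}>\mathfrak M+2$.

At any other level $j$ with $n\in I_j$ we have $Y_{n,j+1}=\exp(Y_{n,j})<\mathfrak M+2$. For a given $n$, this happens at most $\log^*\mathfrak M+2$ times. Hence
\begin{equation}\label{count}
2^{-\kappa(n,m)}\ge\gamma\,2^{w(n)-w(m)} .
\end{equation}

(a) One implication is Theorem \ref{T1}. Let $\alpha$ be a covering number, and put
$$\nu_m=2\sum_{n\le m}(\lambda_n+2^{-n})\,2^{w(m)-w(n)-\epsilon(m-n)} .$$
By the density assumption and \eqref{cf}, $w(m)-w(n)\le\frac\epsilon2(m-n)+C_\alpha$. So $\nu$ is summable. For $m\ge n$ we have $\nu_m\ge\nu_n2^{w(m)-w(n)-\epsilon(m-n)}$. So \eqref{count} gives
$$\sum_{m\ge n}\nu_m2^{-\kappa(n,m)}\ge\frac{\gamma\nu_n}{1-2^{-\epsilon}}\ge2\mathbf C\nu_n .$$
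By \eqref{last}, the same sum is at least $2(2^{-\kappa(n)}+2^{-n})$. The average of these two bounds is $A(\mathbf C)$, and Theorem \ref{T2} applies.

(b) Put $\mathfrak B_m=\sum_{j\ge m}|\theta_m\cdots\theta_{j-1}|\,\ell_j$. A number is a Herman number if for every $n$ there is $m\ge n$ with $Y_{n,m}\ge\mathfrak B_m$; see \cite{Yoc02}, and \cite{Che23} for the nearest-integer form used here. For a Herman number, $P_\alpha$ has a Siegel disk with $c_0$ on its boundary \cite{Her}.

Suppose that every $\kappa(n)$ is finite. For large $m$ we then have $Y_{n+2,m}=\ell_m-1+|\theta_m|Y_{n+2,m+1}$, so $Y_{n+2,m}\ge\mathfrak B_m-2$. Also $Y_{n,m}\ge Y_{n+2,m}+2$. Thus $\alpha$ is a Herman number.

So if $\alpha\in\mathcal C\cup\mathcal E$, then some $\kappa(n)$ is infinite. Since the shadows are intervals, $\kappa(n)=\infty$ for all large $n$. Hence $\alpha$ is a covering number, and $\lambda_n=0$ for large $n$. The assumption on the upper density gives $w(m)\le\frac\epsilon2m+C_\alpha$. This is now enough to make the sequence $\nu$ above summable, and we conclude as in (a).
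\end{proof}

\begin{proof}[The proof of Corollary \ref{C1}]
Theorem \ref{T3}(a) applies with $\mathfrak M=1$. In this proof constants may depend on $\mathfrak p$. Put $L_j=\log^*A_j$, so that $L_j\le L_{j+1}\le L_j+1$. Let $m_j$ be the level corresponding to $A_j$ in \eqref{cf}. At all other levels $e^{\ell_m}<3$, and $I_m$ has at most two elements.

Fix $n\in(m_{i-1},m_i]$ and put $y_j=Y_{n,m_j}$ for $j\ge i$. We always have $y_i\preceq1$ and $y_{j+1}\preceq e^{y_j}$. If $n\in I_{m_j}$, then $y_{j+1}\ge e^{y_j}$. If $n\notin I_{m_j}$, then $y_{j+1}\ge A_j+1\ge\ell_{m_{j+1}}$, so $n\notin I_{m_{j+1}}$. Thus the indices $j$ with $n\in I_{m_j}$ form an initial segment of $[i,\infty)$, and there is an integer $C$ such that
\begin{equation}\label{length}
j-i\le L_j-C\ \Longrightarrow\ n\in I_{m_j}\ \Longrightarrow\ j-i\le L_j+C .
\end{equation}
In particular $\kappa(n)\ge L_i-C$. If $\sum2^{-L_j}<\infty$, then $\alpha$ is a covering number by the Borel--Cantelli lemma.

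Conversely, let $\alpha$ be a covering number. The initial segment property gives
$$2^{-\kappa(n,m)}\preceq2^{-\kappa(n)}+2^{-(m-n)/\mathfrak p}.$$
We insert this in \eqref{last}. Since $\sum_{m\ge n}\lambda_m\to0$, we get $2^{-\kappa(n)}\preceq\sum_{m\ge n}\lambda_m2^{-(m-n)/\mathfrak p}$ for large $n$. So $\sum_n2^{-\kappa(n)}<\infty$.

For each $j$ with $L_{j+1}=L_j$, put $i=j-L_j-C$. These integers $i$ are distinct, and all but finitely many are greater than $1$. By \eqref{length}, $m_i\notin I_{m_{j+1}}$, so $\kappa(m_i)\le L_j+O(1)$. Hence the sum of $2^{-L_j}$ over these $j$ converges. The remaining $j$ have distinct values $L_j$, so they contribute at most $2$.
\end{proof}

\begin{thebibliography}{McM98}
\bibitem[AL08]{AL08} A. Avila and M. Lyubich, \emph{Hausdorff dimension and conformal measures of Feigenbaum Julia sets}, J. Amer. Math. Soc. 21 (2008).
\bibitem[AL22]{AL22} A. Avila and M. Lyubich, \emph{Lebesgue measure of Feigenbaum Julia sets}, Ann. of Math. 195 (2022).
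\bibitem[BC]{BC} X. Buff and A. Ch\'eritat, \emph{Quadratic Julia sets with positive area}, Ann. of Math. 176 (2012).
\bibitem[Che19]{Che19} D. Cheraghi, \emph{Typical orbits of quadratic polynomials with a neutral fixed point: non-Brjuno type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem[Che23]{Che23} D. Cheraghi, \emph{Arithmetic geometric model for the renormalisation of irrationally indifferent attractors}, Nonlinearity 36 (2023).
\bibitem[Ch09]{Ch09} A. Ch\'eritat, \emph{The hunt for Julia sets with positive measure}, in: Complex Dynamics: Families and Friends, A K Peters, 2009.
\bibitem[DL]{DL} D. Dudko and M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.
\bibitem[DL2]{DL2} D. Dudko and M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization. Variation I: Sector renormalization}, manuscript.
\bibitem[DLL]{DLL} D. Dudko, W. R. Lim and M. Lyubich, \emph{Rigidity of the attractor of neutral renormalization}, arXiv:2609.37383.
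\bibitem[DLZ]{DLZ} D. Dudko, Y. Luo and R. Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.
\bibitem[Dv]{Dv} A. Dvoretzky, \emph{On covering a circle by randomly placed arcs}, Proc. Nat. Acad. Sci. USA 42 (1956).
\bibitem[FFS]{FFS} P. J. Fitzsimmons, B. Fristedt and L. A. Shepp, \emph{The set of real numbers left uncovered by random covering intervals}, Z. Wahrsch. Verw. Gebiete 70 (1985).
\bibitem[Her]{Her} M. Herman, \emph{Are there critical points on the boundaries of singular domains?}, Comm. Math. Phys. 99 (1985).
\bibitem[Lim]{Lim} W. R. Lim, \emph{Lebesgue measure of the postcritical set of neutral quadratic polynomials}, arXiv:2609.35563.
\bibitem[McM94]{McM94} C. McMullen, \emph{Complex Dynamics and Renormalization}, Ann. of Math. Studies 135, Princeton, 1994.
\bibitem[McM98]{McM98} C. McMullen, \emph{Self-similarity of Siegel disks and Hausdorff dimension of Julia sets}, Acta Math. 180 (1998).
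\bibitem[PM]{PM} R. P\'erez-Marco, \emph{Sur une question de Dulac et Fatou}, C. R. Acad. Sci. Paris 321 (1995).
\bibitem[PZ]{PZ} C. L. Petersen and S. Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. 159 (2004).
\bibitem[QQ]{QQ} J. Qiao and H. Qu, \emph{Arithmetic conditions for Julia sets to have positive area}, arXiv:2608.24316.
\bibitem[Yoc95]{Yoc95} J.-C. Yoccoz, \emph{Petits diviseurs en dimension $1$}, Ast\'erisque 231 (1995).
\bibitem[Yoc02]{Yoc02} J.-C. Yoccoz, \emph{Analytic linearization of circle diffeomorphisms}, in: Dynamical Systems and Small Divisors, Lecture Notes in Math. 1784, Springer, 2002.
\end{thebibliography}
\end{document}
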